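\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label={\normalfont(\roman*)},nosep}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\hsd}{\mathcal{H}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Per}{Per}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Minimal representatives of topologically minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
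We use min-max methods to prove Bachman's conjecture that topologically minimal surfaces are isotopic to minimal surfaces, in closed three-manifolds without stable minimal surfaces of low genus, and we show that this hypothesis cannot be dropped. We deduce that every lens space $L(p,q)$ with $q\not\equiv\pm1$ and positive Ricci curvature contains embedded minimal surfaces of every positive genus.
\end{abstract}

\section{Introduction}

A classical problem asks which embedded surfaces in a Riemannian three-manifold $M$ are isotopic to minimal surfaces. Meeks, Simon and Yau \cite{MSY} treated incompressible surfaces by minimising area. Compressible surfaces call for the min-max theory of Simon and Smith \cite{Smith}, in which topology can be lost in the limit. Pitts and Rubinstein \cite{PR} conjectured that, up to a one-sided exception, no such loss is necessary for strongly irreducible Heegaard surfaces. This was confirmed by Ketover, Marques and Neves \cite{KMN} for positive Ricci curvature and by Ketover, Liokumovich and Song \cite{KLS} in general.

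Bachman \cite{Bachman} placed these two classes of surfaces at the bottom of a hierarchy. An essential simple closed curve on a surface $S\subset M$ is \emph{compressing} if it bounds an embedded disc whose interior is disjoint from $S$. The isotopy classes of compressing curves are the vertices of the \emph{disc complex} $\D$, and vertices span a simplex if they have disjoint representatives. (Taking the discs as vertices gives a homotopy equivalent complex.) The surface $S$ is \emph{topologically minimal} if $\D$ is not contractible. Its \emph{topological index} is the least $n$ for which $\pi_{n-1}(\D)$ is nontrivial. Index $0$ means incompressible and index $1$ means strongly irreducible. Bachman conjectured, with hyperbolic metrics in mind, that a surface of topological index $n$ is isotopic to a minimal surface of Morse index at most $n$.

Beyond index one, most is known about the three-sphere. Lawson \cite{Lawson} constructed minimal surfaces of every genus for the round metric. Chu \cite{Chu} extended this to all metrics of positive Ricci curvature and raised the corresponding questions for other three-manifolds. His proof rests on the work of Chu, Li and Wang \cite{CL,CLW}, who control the genus by means of families of singular surfaces, and on the multiplicity one theorem of Wang and Zhou \cite{WZ}. Ketover \cite{Ketover} studied two-parameter families which flip a Heegaard surface and found minimal surfaces of genus two in many round lens spaces. In this article we treat arbitrary topological index.

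\textbf{Notation.}
Ambient manifolds are connected and orientable. Unless stated otherwise, surfaces are closed, smooth and embedded, and curves on them are simple and closed. We write $\hsd^2$ for area, $|E|$ for the volume of $E\subset M$ and $i(\cdot,\cdot)$ for the geometric intersection number.

\begin{theorem}\label{thm:main}
Let $M$ be a closed, irreducible Riemannian three-manifold. Let $S\subset M$ be a connected, separating surface of genus $g$ and topological index $n\geq1$ which is not contained in a ball. Then at least one of the following statements holds.
\begin{enumerate}
\item\label{main-i} $S$ is isotopic to a minimal surface of Morse index at most $n$.
\item\label{main-ii} $M$ contains a two-sided, stable minimal surface of genus at most $g/2$.
\item\label{main-iii} $M$ contains a one-sided minimal surface whose two-sided double cover is stable and has genus at most $g$.
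\end{enumerate}
\end{theorem}

The metric need not be generic. Alternatives \ref{main-ii} and \ref{main-iii} are impossible, for example, if $M$ is a hyperbolic $\Z_2$-homology sphere and $g\leq3$. For positive Ricci curvature they are impossible in every genus, and $M$ is a spherical space form, hence irreducible.

\begin{corollary}\label{cor:ricci}
Let $M$ be a closed three-manifold with positive Ricci curvature which is not diffeomorphic to $\mathbb{S}^3$. Then every Heegaard surface of topological index $n$ in $M$ is isotopic to a minimal surface of Morse index at most $n$.
\end{corollary}

The sphere must be excluded, since the Clifford torus has topological index $1$ and Morse index $5$. As an application we extend the theorems of Lawson and Chu to lens spaces.

\begin{theorem}\label{thm:lens}
Let $M$ be a lens space $L(p,q)$ with $q\not\equiv\pm1\pmod p$, equipped with any metric of positive Ricci curvature. For every $g\geq1$ it contains an embedded minimal surface $\Gamma_g$ with the following properties.
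\begin{enumerate}
\item $\Gamma_g$ is connected and orientable and has genus $g$.
\item $\Gamma_g$ has Morse index at most $\max\{1,2g-2\}$.
\end{enumerate}
\end{theorem}

Our strategy bears some resemblance to Schulz's \cite{Schulz} construction of free boundary minimal discs and annuli in ellipsoids. He sweeps out the domain by parallel copies of a standard surface joined by necks. He then identifies the min-max limit by combining control of its multiplicity with a topological feature of the sweepout which no degenerate limit can share. In \cite{Schulz} this feature comes from symmetry: it is the way in which the surfaces meet the axes of rotation. We have no symmetry and use the disc complex instead. A surface close to a degenerate limit contains a small essential curve, and all surfaces with such a curve can be mapped continuously to $\D$. A nontrivial sphere in $\D$ therefore prevents a whole sweepout from degenerating. For Theorem~\ref{thm:lens} we find the required topology in $\D$ by joining two parallel Heegaard tori with $g-1$ necks. We construct the sweepouts in section~\ref{sec:sweepout}, estimate their width in section~\ref{sec:width} and prove both theorems in section~\ref{sec:control}.

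The last result shows that the conjecture fails without an exception and that the bound $g/2$ in Theorem~\ref{thm:main} cannot be lowered. The surface in it is familiar to topologists (cf.~\cite{Scharlemann}).

\begin{theorem}\label{thm:counter}
Let $M$ be a closed hyperbolic three-manifold containing a connected, two-sided, totally geodesic surface $F$. Then $M$ contains a separating surface $S$, not contained in a ball, with the following properties.
\begin{enumerate}
\item $S$ has topological index $1$ and twice the genus of $F$.
\item $S$ is not isotopic to any minimal surface.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $F^\circ$ be $F$ minus an open disc and let $S=\partial(F^\circ\times[-1,1])$ in a collar of $F$. Thus $S$ consists of two copies of $F$ joined by a neck. Since $F$ is incompressible, an outermost arc argument shows that the meridian of the neck is the only curve which compresses to the outside. Curves which compress to the inside exist, and they all cross this meridian because $F^\circ\times\{\pm1\}$ is incompressible in $F^\circ\times[-1,1]$. Hence $\D$ is disconnected.

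The image of $\pi_1(S)$ in $\pi_1(M)$ is $\pi_1(F)$. So $S$ lies in no ball, and every surface isotopic to $S$ lifts to the covering $(F\times\R,\cosh^2(t)g_F+dt^2)$. By the maximum principle, the only closed minimal surface in this covering is $F\times\{0\}$, which has the wrong genus.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} does not decide whether \ref{main-i} holds when \ref{main-ii} or \ref{main-iii} does. For Heegaard surfaces of index one, \cite{KLS} gives more in that situation. We also do not know which genera occur in $L(p,1)$.
\end{remark}

\section{Sweepout construction}\label{sec:sweepout}

In this section $M$ is either closed and irreducible or the flat solid torus $\R^2\times\mathbb{S}^1$. We fix a connected, separating surface $S\subset M$ of genus $g$ which is not contained in a ball. In particular $g\geq1$. Let $\E$ be the space of embeddings $S\to M$ which are isotopic to the inclusion, with the smooth topology. We call $f\in\E$ \emph{$\delta$-thin} if $\diam f(c)<\delta$ for some essential curve $c\subset S$. This is an open condition.

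\begin{lemma}\label{lem:surgery}
Let $\Sigma$ be isotopic to $S$.
\begin{enumerate}
\item\label{surg-i} Surgery of $\Sigma$ along a disc whose boundary is inessential in $\Sigma$ produces a sphere and a surface isotopic to $S$.
\item\label{surg-ii} Let $P$ be a sphere or a properly embedded plane transverse to $\Sigma$, such that no component of $\Sigma\cap P$ is compressing. Then $S$ is isotopic to a surface disjoint from $P$, which can be chosen to contain any given essential curve of $\Sigma$ disjoint from $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
The surgery disc and the disc in $\Sigma$ with the same boundary form a sphere, which bounds a ball. This ball does not contain the rest of $\Sigma$, because $S$ lies in no ball. Pushing one disc across the ball to the other proves \ref{surg-i}.

In \ref{surg-ii}, a component of $\Sigma\cap P$ which is innermost on $P$ must be inessential in $\Sigma$. We apply \ref{surg-i}, discard the sphere and repeat. Each step is an isotopy which changes the surface only in a disc bounded by a curve next to $P$. It thus preserves the hypothesis and the given essential curve.
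\end{proof}

The next lemma is an analogue of the map from the thin part of Teichm\"uller space to the curve complex (cf.~\cite{Harer}). For $f\in\E$ and an isotopy class $\alpha$ of essential curves on $S$ let
\begin{align*}
d_f(\alpha)&:=\inf_{c\in\alpha}\diam f(c), &
t_f(\alpha)&:=\inf_{i(\alpha,\beta)>0}d_f(\beta), &
\omega_\alpha(f)&:=\max\{t_f(\alpha)-d_f(\alpha),0\}.
\end{align*}
Let $\delta_0$ be $5^{-3g}$ times the injectivity radius of $M$. We give $\D$ the metric topology. This does not change its homotopy type and makes it an absolute neighbourhood retract.

\begin{lemma}\label{lem:w}
Summing over the vertices of $\D$, the formula
\[
w(f):=\frac{\sum_\alpha\omega_\alpha(f)\,\alpha}{\sum_\alpha\omega_\alpha(f)}
\]
defines a continuous map from the set of $\delta_0$-thin embeddings to $\D$.
\end{lemma}

\begin{proof}
If $\omega_\alpha(f),\omega_\beta(f)>0$ and $i(\alpha,\beta)>0$, then $t_f(\alpha)\leq d_f(\beta)<t_f(\beta)\leq d_f(\alpha)<t_f(\alpha)$, which is absurd. Hence the vertices of positive weight span a simplex, and there are fewer than $3g$ of them. The functions $\omega_\alpha$ are uniformly Lipschitz for the $C^0$-distance. It remains to find a vertex of positive weight.

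Let $\Sigma=f(S)$ and let $y$ be a point on an essential curve in $\Sigma$ of diameter less than $\delta_0$. For $0\leq j<3g$ choose $r_j\in[5^j\delta_0,\frac54 5^j\delta_0]$ such that $\partial B_{r_j}(y)$ is transverse to $\Sigma$. Each of these spheres contains a compressing curve of $\Sigma$, since otherwise Lemma~\ref{lem:surgery}~\ref{surg-ii} would move $S$ into the ball $B_{r_j}(y)$. Among these $3g$ disjoint essential curves two are isotopic, say those with indices $j<\ell$. Let $\alpha$ be their class. Every curve crossing $\alpha$ meets both of them. Therefore
\[
t_f(\alpha)\geq r_\ell-r_j\geq3r_j>2r_j\geq d_f(\alpha).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:family}
Let $u\colon\partial\mathbb{B}^n\to\D$ be continuous. There exists $\Lambda<\infty$ such that for every $0<\delta\leq\delta_0$ there is a continuous family $\{f_x\}_{x\in\mathbb{B}^n}$ in $\E$ with the following properties.
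\begin{itemize}[nosep]
\item $\hsd^2(f_x(S))\leq\Lambda$ for all $x\in\mathbb{B}^n$.
\item $f_x$ is $\delta$-thin for all $x\in\partial\mathbb{B}^n$, and $x\mapsto w(f_x)$ is homotopic to $u$ on $\partial\mathbb{B}^n$.
\end{itemize}
The same $\Lambda$ works for all nearby metrics.
\end{lemma}

\begin{proof}
We may assume that $u$ takes values in a finite subcomplex. We represent its vertices $\alpha$ by geodesics for a constant curvature metric on $S$. We span them by least area discs $E_\alpha$ for auxiliary metrics with convex boundary on the two sides of $S$, after truncating $M$ if it is the solid torus. By \cite{MY} these discs are embedded, and they are disjoint whenever their boundaries are.

We thicken each $E_\alpha$ to a closed ball $B_\alpha$ which meets $S$ in an annulus around $\partial E_\alpha$, such that adjacent vertices have disjoint balls. We identify $B_\alpha$ with $\{|y|\leq2\}\subset\R^3$ so that $E_\alpha\subset\{|y|\leq1\}$. Let $\{\varphi_\alpha^s\}_{0\leq s<1}$ be a radial isotopy starting at the identity and supported in the interior of $B_\alpha$, such that $\varphi^s_\alpha(y)=(1-s)y$ for $|y|\leq1$. It can be chosen with Lipschitz constants bounded independently of $s$.

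Let $u_\alpha$ be the barycentric coordinates of $u$. For $x=r\theta$ with $\theta\in\partial\mathbb{B}^n$ let $x_\alpha:=r\,u_\alpha(\theta)/\max_\beta u_\beta(\theta)$. Given a small $\tau>0$, let $f_x$ be the restriction to $S$ of the composition of all $\varphi_\alpha^{(1-\tau)x_\alpha}$. The nontrivial factors have disjoint supports, so the area is bounded independently of $\tau$.

If $x\in\partial\mathbb{B}^n$, then $x_\alpha=1$ for some $\alpha$, and $d_{f_x}(\alpha)\leq C\tau$. The image of a curve crossing $\alpha$ meets both $f_x(\partial E_\alpha)$ and $\partial B_\alpha$, so $t_{f_x}(\alpha)$ is bounded from below independently of $\tau$. For small $\tau$ it follows that $f_x$ is $\delta$-thin and $\omega_\alpha(f_x)>0$. The point with coordinates proportional to $u_\beta(x)\omega_\beta(f_x)$ is therefore well defined. It lies in the simplex carrying $u(x)$ and in the simplex carrying $w(f_x)$. Two linear homotopies complete the proof.
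\end{proof}

The following fact also follows from the main result of \cite{Bachman}.

\begin{lemma}\label{lem:solid}
If $M=\R^2\times\mathbb{S}^1$, then $\D$ is contractible.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:surgery}~\ref{surg-ii}, every surface isotopic to $S$ has a compressing curve in some plane $\R^2\times\{z\}$. In particular $\D$ is nonempty. Given $u$, we compose the family from Lemma~\ref{lem:family} with the maps $(y,z)\mapsto(sy,z)$ for $0<s\leq1$. These maps do not increase distances, and for small $s$ they make all members $\delta_0$-thin. Applying $w$ gives a null-homotopy of $u$.
\end{proof}

We now describe the surfaces for Theorem~\ref{thm:lens}. Let $M$ be a lens space with Heegaard torus $T$. We write $M=V_+\cup V_-$ with solid tori $V_\pm$ overlapping in a collar $T\times[-2,2]$. Given $k\geq1$, we divide an oriented essential curve $\lambda\subset T$ into $2k$ segments, alternately called \emph{slits} and \emph{gaps}. Let $T_k$ be obtained from $T$ by removing a thin open disc around each slit and let
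\[
S_k:=\partial\bigl(T_k\times[-1,1]\bigr)
\]
with rounded corners. This surface consists of two tori joined by $k$ necks and is a Heegaard surface of genus $k+1$. We call $T_k\times[-1,1]$ its \emph{inside}. Let $\D_k$ be the disc complex of $S_k$ in $M$ and let $\D_k^\pm\subset\D_k$ be its disc complex in $V_\pm$. All simplicial chains have coefficients in $\Z_2$. The next lemma removes one handle at a time, in the spirit of Mess' subgroups of the mapping class group \cite{Mess}.

\begin{lemma}\label{lem:cycle}
There exist reduced $(2k-2)$-cycles $c_k$ in $\D_k^+\cap\D_k^-$ and, for $k\geq2$, chain maps $R\colon C_*(\D_k)\to C_{*-2}(\D_{k-1})$ with the following properties.
\begin{itemize}[nosep]
\item $c_1$ is a sum of two vertices, exactly one of which compresses to the inside.
\item $Rc_k=c_{k-1}$, and $R$ maps chains in $\D_k^\pm$ to chains in $\D_{k-1}^\pm$.
\end{itemize}
\end{lemma}

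\begin{proof}
An \emph{interval} is a nonempty, connected union of closed segments other than $\lambda$ itself. The collections of intervals which are pairwise nested or disjoint form a simplicial sphere $Q_k$ of dimension $2k-2$, namely the boundary of the polytope dual to the cyclohedron \cite{CD}.

We choose disc neighbourhoods $N_I\subset T$ of the intervals which are strictly nested or disjoint whenever the intervals are. The holes of $T_k$ are taken much thinner than all of them. We assign a curve $\alpha_I\subset S_k$ to every interval $I$.
\begin{itemize}[nosep]
\item If $I$ begins and ends with a slit, then $\partial N_I\subset T_k$. We set $\alpha_I:=\partial N_I\times\{1\}$, which compresses to the outside.
\item Otherwise $\partial N_I\cap T_k$ consists of one or two essential arcs. Let $a$ be this arc, respectively the one to the left of $\lambda$. We set $\alpha_I:=\partial(a\times[-1,1])$, which compresses to the inside.
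\end{itemize}
All the discs lie in the collar. Different intervals give nonisotopic curves or arcs in $T_k$, hence nonisotopic curves in its double $S_k$. Thus $I\mapsto\alpha_I$ embeds $Q_k$ in $\D_k^+\cap\D_k^-$. Let $c_k$ be the sum of the top simplices of the image. For $k=1$ the two vertices are the boundary of a vertical disc and the meridian of the neck. The latter does not compress to the inside.

Let $k\geq2$ and let $I_0$ consist of a gap and the following slit $s$. The ball $B=N_{I_0}\times[-\frac32,\frac32]$ meets $S_k$ in a one-holed torus which has boundary $\alpha_{I_0}$ and contains $\alpha_s$. Filling in the hole at $s$ replaces this one-holed torus by a disc and turns $S_k$ into $S_{k-1}$.

Consider a vertex in the link of the edge $e=\{\alpha_{I_0},\alpha_s\}$ in $\D_k$. It is represented by a curve outside $B$ which is not parallel to $\alpha_{I_0}$, so it is essential in $S_{k-1}$. An innermost disc argument makes its compressing disc disjoint from $B$, within $V_\pm$ if the disc lies there. We obtain a simplicial map $\psi$ from the link of $e$ to $\D_{k-1}$ which respects the subcomplexes $\D^\pm$. We set $R\sigma:=\psi_\#(\sigma\setminus e)$ for simplices $\sigma\supset e$ and $R\sigma:=0$ otherwise. This is a chain map.

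The link of $\{I_0,s\}$ in $Q_k$ consists of the intervals which strictly contain $I_0$ or are disjoint from it. Deleting the two segments of $I_0$ is an isomorphism from this link onto $Q_{k-1}$, and on the curves $\alpha_I$ it agrees with $\psi$. Hence $Rc_k=c_{k-1}$.
\end{proof}

\section{Width estimate}\label{sec:width}

Let $M$, $S$ and $n$ be as in Theorem~\ref{thm:main} and let $0<\delta\leq\delta_0$. A \emph{$\delta$-sweepout} consists of compact sets $Z\subset X\subset\R^n$ and a continuous family $\{f_x\}_{x\in X}$ in $\E$ such that
\begin{itemize}[nosep]
\item $f_x$ is $\delta$-thin for all $x\in Z$,
\item the map $Z\ni x\mapsto w(f_x)\in\D$ has no continuous extension to $X$.
\end{itemize}
The members over $Z$ are neither fixed nor required to have small area.

\begin{lemma}\label{lem:operations}
Let $(X,Z,f)$ be a $\delta$-sweepout.
\begin{enumerate}
\item\label{op-i} A homotopy of $f$ during which the members over $Z$ stay $\delta$-thin yields a $\delta$-sweepout.
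\item\label{op-ii} If $Y\subset X$ is compact and $f_x$ is $\delta$-thin for all $x\in Y$, then $f$ restricts to a $\delta$-sweepout $(X',Z',f)$ with $X'\subset X\setminus Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim \ref{op-i} is Borsuk's homotopy extension theorem. For \ref{op-ii} let $O\supset Y$ be open in $X$ such that all members over $\overline O$ are $\delta$-thin. Let $X':=X\setminus O$ and $Z':=(Z\cup\overline O)\cap X'$. An extension from $Z'$ to $X'$, together with $w\circ f$ on $\overline O$, would be an extension from $Z$ to $X$.
\end{proof}

We fix one side of $S$ and denote the corresponding side of $f(S)$ by $\Omega_f$. Let $\K$ be the closure of the set of pairs $[f]:=(f(S),\Omega_f)$, with the varifold topology in the first entry and the $L^1$-topology in the second. This space is metrisable, and its closed subsets of bounded mass are compact.

\begin{lemma}[Limits of surfaces which are not thin]\label{lem:thick}
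Let $\Omega\subset M$ be open with smooth boundary $\Gamma$, possibly empty. Suppose $[f_j]\to(\Gamma,\Omega)$ and that for some $\delta>0$ no $f_j$ is $\delta$-thin. Then $\Gamma$ has a connected component which is isotopic to $S$.
\end{lemma}

\begin{proof}
Let $\Sigma_j=f_j(S)$. We choose a smooth triangulation of $M$ transverse to $\Gamma$, with simplices of diameter less than $\delta$, such that $\Gamma$ meets each tetrahedron in at most one normal disc. Let $N_0$ be the number of edges meeting $\Gamma$. Let $\psi_v$ be a smooth family of diffeomorphisms, parametrised by a closed Euclidean ball $U$, such that $\psi_0$ is the identity and $v\mapsto\psi_v(y)$ is a submersion for every $y\in M$. We take $U$ so small that the images of the triangulation under all $\psi_v$ have the same properties.

Let $N(\Sigma,v)$ be the number of points in which a surface $\Sigma$ meets the image of the one-skeleton under $\psi_v$. By the area and coarea formulae,
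\[
\int_UN(\Sigma,v)\,dv=\int_\Sigma\Theta(y,T_y\Sigma)\,d\hsd^2(y)
\]
for a bounded, upper semicontinuous function $\Theta$ independent of $\Sigma$. Hence the mean value of $N(\Sigma_j,\cdot)$ is at most $N_0+o(1)$. On the other hand $\Omega_{f_j}\to\Omega$ in $L^1$. So for all $v$ outside a set of measure $o(1)$, the sets $\Omega_{f_j}$ and $\Omega$ contain the same vertices, and then $\Sigma_j$ meets each of the $N_0$ edges meeting $\Gamma$. For large $j$ we can therefore fix $v$ such that $\Sigma_j$ is transverse to the triangulation, meets each of these edges exactly once and misses all others.

Thus $\Sigma_j$ meets each face in closed curves and in at most one arc, which joins the same edges as the corresponding arc of $\Gamma$. The closed curves have diameter less than $\delta$, so they are inessential in $\Sigma_j$. We remove them by surgery, innermost ones first. By Lemma~\ref{lem:surgery}~\ref{surg-i} the result consists of spheres and one surface $\Sigma'$ isotopic to $S$.

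As $\Sigma'$ lies in no ball, each of its pieces in a tetrahedron has exactly one boundary curve. A piece of positive genus would contain a nonseparating curve avoiding the surgery discs. This would be an essential curve on $\Sigma_j$ of diameter less than $\delta$. Hence all pieces are discs. So $\Sigma'$ is a normal surface with the same normal discs as a component of $\Gamma$, and the two are isotopic.
\end{proof}

Given $h\in C^\infty(M)$ we define a continuous functional on $\K$ and its width by
\begin{align*}
\A^h(V,\Omega)&:=\|V\|(M)-\int_\Omega h, &
W^h&:=\lim_{\delta\searrow0}\ \inf_{\delta\text{-sweepouts}}\ \max_{x\in X}\A^h([f_x]).
\end{align*}
The limit exists because the infimum is monotone in $\delta$.

\begin{lemma}[Width estimate]\label{lem:width}
There exist $0<a_0\leq\Lambda<\infty$ such that $a_0-\|h\|_{L^1}\leq W^h\leq\Lambda+\|h\|_{L^1}$ for all $h$. The same $\Lambda$ works for all nearby metrics.
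\end{lemma}

\begin{proof}
The upper bound is Lemma~\ref{lem:family}, applied to a map $u$ which is not null-homotopic. Every sweepout has a member which is not $\delta_0$-thin, since otherwise $w\circ f$ would be an extension. Lemma~\ref{lem:thick} with $\Gamma=\emptyset$ shows that the area of such surfaces is bounded away from zero.
\end{proof}

A sequence of $\delta_j$-sweepouts $(X_j,Z_j,f^j)$ is \emph{minimising} if $\delta_j\to0$ and $\max_x\A^h([f^j_x])\to W^h$. Its \emph{limit set} is the compact set of all subsequential limits $\xi$ of pairs $[f^j_{x_j}]$ with $\A^h(\xi)=W^h$.

We recall some notions from \cite{WZ}. A pair $[f]$ is \emph{$(\kappa,\sigma)$-almost minimising} in an open set if no isotopy supported in this set decreases $\A^h$ by at least $\kappa$ while never raising it by more than $\sigma$. We call a collection of $L:=3^{n+1}$ concentric annuli \emph{admissible} if the inner radius of each is more than twice the outer radius of the next smaller one. We call $\xi\in\K$ \emph{$h$-critical} if
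\begin{itemize}[nosep]
\item $\xi$ is stationary for $\A^h$ with respect to all smooth vector fields,
\item there are $[f_j]\to\xi$ and positive $\kappa_j,\sigma_j\to0$ such that $[f_j]$ is $(\kappa_j,\sigma_j)$-almost minimising in at least one annulus of every admissible collection.
\end{itemize}
The set of $h$-critical pairs is closed. The next proof follows the tightening and combinatorial arguments of Pitts \cite{Pitts} (see also \cite{CGK}). The additional point is that the members over $Z$ stay thin.

\begin{lemma}\label{lem:pitts}
The limit set $\C$ of any minimising sequence contains an $h$-critical pair.
\end{lemma}

\begin{proof}
Suppose not, and let $\C_s\subset\C$ be the compact set of stationary pairs. Then there are $\kappa>0$ and an open set $\U\supset\C_s$ with the following property. For all $[f]\in\U$ and $\sigma>0$ there is an admissible collection such that $[f]$ is not $(\kappa,\sigma)$-almost minimising in any of its annuli.

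The varifolds in $\C_s$ have bounded mass and bounded mean curvature. By the monotonicity formula, after shrinking $\U$, there is $r_0>0$ such that $\hsd^2(f(S)\cap B)+\int_B|h|<\kappa$ for all $[f]\in\U$ and all balls $B$ of radius $r_0$. The annuli above thus have outer radius larger than $r_0$. In particular, a set of diameter less than $r_0$ meets at most one annulus of each such collection.

\emph{Tightening.} The compact set $\C\setminus\U$ contains no stationary pair. Hence there are finitely many vector fields $Y_i$ and continuous functions $\chi_i\geq0$ on $\K$ such that the first variation of $\A^h$ along $Y_i$ is at most $-1$ on the support of $\chi_i$, and such that $\chi:=\sum_i\chi_i\leq1$ with equality on $\C\setminus\U$. We move each member $\xi$ by the flow of $\sum_i\chi_i(\xi)Y_i$ for a small, fixed time $\tau$. This lowers $\A^h$ by at least $\tau\chi-C\tau^2\chi^2\geq\tau\chi/2$. The flows are uniformly Lipschitz, so by Lemma~\ref{lem:operations}~\ref{op-i} we obtain a minimising sequence, with $C\delta_j$ in place of $\delta_j$. We keep the old notation for it. Its limit set lies in $\U$. Hence there is $0<\eta<\kappa$ such that for large $j$ all members with $\A^h\geq W^h-\eta$ lie in $\U$.

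\emph{Choice of annuli.} We fix $j$ so large that moreover $\delta_j<r_0$ and $\max\A^h\leq W^h+\kappa/4$, and we drop $j$ from the notation for the sweepout. Let $\sigma:=3^{-n}\eta/16$ and $X^+:=\{x\in X\mid\A^h([f_x])\geq W^h-\eta\}$. We divide $\R^n$ into a grid of closed cubes and call two cubes neighbours if they intersect. If the grid is sufficiently fine, continuity and compactness yield the following data.
\begin{itemize}[nosep]
\item For each cube $Q$ meeting $X^+$ there are an admissible collection as above and an isotopy in each of its annuli. For all $x\in X$ in the doubled cube $2Q$, this isotopy lowers $\A^h([f_x])$ by at least $\kappa/2$ and never raises it by more than $2\sigma$.
\item For each cube $Q$ meeting $Z$ there is a set $G_Q\subset M$ of diameter less than $\delta_j$ which contains an essential curve of $f_x(S)$ for all $x\in X\cap Q$.
\end{itemize}
From the collection of $Q$ we first discard the annuli meeting $G_{Q'}$ for some neighbour $Q'$, including $Q'=Q$. These are at most $3^n$.

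We then assign annuli to the cubes one at a time. Among all remaining annuli of unassigned cubes we take one with least outer radius $\rho$ and assign it to its cube. From the collections of the unassigned neighbours we discard the annuli meeting it. Each neighbour loses at most two annuli, because among any three of its annuli the smallest and the largest are more than $3\rho$ apart. As $L>3^n+2(3^n-1)$, every cube meeting $X^+$ receives an annulus, and neighbours receive disjoint ones.

\emph{Deformation.} Let $\{\psi_Q^s\}_{s\in[0,1]}$ be the isotopy in the annulus assigned to $Q$. Let $\chi_Q$ be a cutoff function equal to $1$ on $Q$ and supported in the interior of $2Q$. We compose $f_x$ with all the maps $\psi_Q^{\chi_Q(x)}$. At most $3^n$ of them are nontrivial and these have disjoint supports, so their effects on $\A^h$ add up. If $x\in Z\cap Q'$, none of the isotopies involved moves $G_{Q'}$. The result is therefore a $\delta_j$-sweepout. It satisfies
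\[
\max\A^h\leq\max\Bigl\{W^h+\frac\kappa4-\frac\kappa2+\frac\eta8,\ W^h-\eta+\frac\eta8\Bigr\}\leq W^h-\frac\eta8.
\]
Since $\eta$ does not depend on $j$ and $\delta_j\to0$, this contradicts the definition of $W^h$.
\end{proof}

\section{Geometric and topological control}\label{sec:control}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:lens}. The multiplicity of the limit is controlled by the following result, whose regularity theory relies on \cite{SS}.

\begin{theorem}[{Wang--Zhou \cite[\S\S\,3--7]{WZ}}]\label{thm:WZ}
Let the metric of $M$ be bumpy and let $\Lambda'>0$. There exists $h\in C^\infty(M)$ with the following properties.
\begin{enumerate}
\item For $\varepsilon>0$, the varifold of any $\varepsilon h$-critical pair $(V,\Omega)$ is induced by an almost embedded $C^{1,1}$-surface which bounds $\Omega$ in the sense of currents.
\item Let $\varepsilon_j\searrow0$ and let $(V_j,\Omega_j)$ be $\varepsilon_jh$-critical with mass at most $\Lambda'$. Then a subsequence of $V_j$ converges to $\sum_im_i\Gamma_i$, where the $\Gamma_i$ are disjoint, connected minimal surfaces and the $m_i$ are positive integers.
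\item If $\Gamma_i$ is two-sided, then $m_i\operatorname{genus}(\Gamma_i)\leq g$, and $m_i=1$ unless $\Gamma_i$ is stable. If $\Gamma_i$ is one-sided, then $m_i$ is even and the double cover of $\Gamma_i$ is stable and has genus at most $g$.
\end{enumerate}
\end{theorem}

In \cite{WZ} this is formulated for the pairs produced by their min-max scheme. The scheme enters the proofs only through the two properties which define $h$-criticality, and $h$ depends only on the metric, $\Lambda'$ and $L$ (cf.~also \cite[\S\S\,2--3]{SSWZ}).

We next study a smooth, nondegenerate critical point $\xi_0=(\Gamma,\Omega_0)$ of a functional $\A=\A^h$, where $\Gamma=\partial\Omega_0$. Let $k$ be its index and let $\phi_1,\dots,\phi_k$ be orthonormal eigenfunctions of the second variation $\mathcal{Q}$ with negative eigenvalues. Let $s$ be the signed distance to $\Gamma$, positive outside $\Omega_0$. We extend the $\phi_i$ to be constant along normal geodesics. Let $\zeta(s)\in[0,1]$ be a cutoff function equal to $1$ near $\Gamma$ and supported in a tubular neighbourhood. For $v\in\R^k$ let $F_v$ be the time-one flow of $\sum_iv_i\phi_i\zeta\nabla s$. These vector fields commute, so $F_v\circ F_{v'}=F_{v+v'}$.

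The following lemma is a version of the local min-max theorems of White \cite{White94} and Marques and Neves \cite{MN21}. We prove it with the selection principle of \cite{CicaleseLeonardi,AFM}.

\begin{lemma}\label{lem:local}
There are $r,c>0$ and a compact neighbourhood $\N$ of $\xi_0$ in $\K$ such that every $\xi\in\N$ has the following properties.
\begin{enumerate}
\item\label{loc-i} On $\{|v|\leq2r\}$ the function $v\mapsto\A(F_v\xi)$ has Hessian at most $-2c$. Its maximum point $m(\xi)$ depends continuously on $\xi$ and satisfies $|m(\xi)|<r$.
\item\label{loc-ii} If $m(\xi)=0$ and $\A(\xi)\leq\A(\xi_0)$, then $\xi=\xi_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim \ref{loc-i} holds because the function depends continuously on $\xi$ in $C^2$. For a set $E$ of finite perimeter we write $\A(E)=\Per(E)-\int_Eh$ and
\begin{align*}
P(E)&:=\Bigl(\int_M(1_E-1_{\Omega_0})\zeta\phi_i\Bigr)_{i=1}^k, &
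\A^*(E)&:=\A(E)+\mu|P(E)|^2.
\end{align*}
We choose $\mu$ so large that $\frac12\mathcal{Q}(u,u)+\mu\sum_i(\int_\Gamma u\phi_i)^2$ is coercive on $H^1(\Gamma)$. If $E$ is bounded by the normal graph of $u$, then $\A^*(E)-\A^*(\Omega_0)$ equals this form up to an error $o(\|u\|_{H^1}^2)$ as $\|u\|_{C^1}\to0$. So $\Omega_0$ strictly minimises $\A^*$ among $C^1$-small graphs.

We claim that it is a strict local minimiser in $L^1$. Otherwise there are sets $E_j$ with $\A^*(E_j)\leq\A^*(\Omega_0)$ and $0<d_j:=|E_j\sd\Omega_0|\to0$. The divergence theorem for $\zeta\nabla s$ gives a constant $C_0>0$ such that $\A^*(E)\geq\A^*(\Omega_0)-C_0|E\sd\Omega_0|$ for all $E$. Let $E_j'$ minimise $\A^*(E)+2C_0\bigl||E\sd\Omega_0|-d_j\bigr|$ and let $d_j':=|E_j'\sd\Omega_0|$. Comparison with $E_j$ gives $\A^*(E_j')\leq\A^*(\Omega_0)$ and $2|d_j'-d_j|\leq d_j'$. Hence $0<d_j'\to0$. Moreover $\Per(E_j')\leq\Per(E)+C|E\sd E_j'|$ for all $E$, with $C$ independent of $j$. By the regularity theory for almost minimisers of perimeter (see e.\,g.~\cite[\S\,4]{AFM}), the boundaries $\partial E_j'$ are graphs over $\Gamma$ which tend to zero in $C^1$. This contradiction proves the claim.

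The map $v\mapsto P(F_v\Omega_0)$ vanishes at $0$, where its derivative is the identity. We take first $r$ and then $\N$ small. By degree theory, for every $\xi=(V,\Omega)\in\N$ there is $|v|\leq r$ with $P(F_v\Omega)=0$, and the claim applies to $F_v\Omega$. If $m(\xi)=0$, then
\[
\A(\xi)-c|v|^2\geq\A(F_v\xi)\geq\A^*(F_v\Omega)\geq\A(\xi_0),
\]
where the second step is lower semicontinuity of the perimeter. If also $\A(\xi)\leq\A(\xi_0)$, we conclude that $v=0$, $\Omega=\Omega_0$ and $\|V\|(M)=\hsd^2(\Gamma)$. Reshetnyak's continuity theorem then gives $V=\Gamma$.
\end{proof}

We now remove unwanted critical points from the limit set. Cutting off the part of a sweepout near a solution of lower genus is an idea of Chu and Li \cite{CL}. Here no surface needs to be pinched. The treatment of large index follows \cite{MN16}.

\begin{lemma}\label{lem:avoid}
Let $\xi_0=(\Gamma,\Omega_0)$ be as above with $\A(\xi_0)=W^h$. Suppose that no component of $\Gamma$ is isotopic to $S$, or that $k>n$. Then, given a minimising sequence with limit set $\C$, there is another one whose limit set is contained in $\C\setminus\{\xi_0\}$.
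\end{lemma}

\begin{proof}
Let $\N'$ be a compact neighbourhood of $\xi_0$ in the interior of $\N$. We first arrange that $m\neq0$ for all members in $\N'$, without enlarging the limit set.

Suppose that no component of $\Gamma$ is isotopic to $S$. Consider the compact sets
\[
Y_j:=\{x\in X_j\mid[f_x^j]\in\N,\ m([f_x^j])=0\}.
\]
By Lemma~\ref{lem:local}~\ref{loc-ii} the members over $Y_j$ converge uniformly to $\xi_0$. By Lemma~\ref{lem:thick} they are $\delta_j'$-thin for some $\delta_j'\to0$, and we may assume $\delta_j'\geq\delta_j$. Lemma~\ref{lem:operations}~\ref{op-ii} removes them.

Suppose instead that $k>n$. The map $x\mapsto m([f_x^j])$ is defined on a compact subset of $\R^n$ and takes values in $\R^k$. It is therefore a uniform limit of maps without zeros. So there is a continuous $v_j\colon X_j\to\R^k$ with $|v_j|\leq1/j$ which nowhere agrees with it. We replace $f_x^j$ by $F_{v_j(x)}\circ f_x^j$. Since $m(F_v\xi)=m(\xi)-v$, this has the desired effect for large $j$.

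Now let $\chi\colon\K\to[0,1]$ be continuous, supported in $\N'$ and equal to $1$ near $\xi_0$. We apply $F_v$ with $v=-r\chi(\xi)m(\xi)/|m(\xi)|$ to each member $\xi\in\N'$. By Lemma~\ref{lem:local}~\ref{loc-i} this lowers $\A$ by at least $cr^2\chi(\xi)^2$. All diffeomorphisms used are uniformly Lipschitz, so by Lemma~\ref{lem:operations}~\ref{op-i} the new sequence is minimising. Along any sequence of new members with $\A\to W^h$ we must have $\chi\to0$. The new limit set thus lies in $\C\cap\{\chi=0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that \ref{main-ii} and \ref{main-iii} fail, and let $\Lambda$ be as in Lemma~\ref{lem:width}. For all metrics smoothly close to the given one, \ref{main-ii} and \ref{main-iii} still fail among surfaces of area at most $\Lambda+1$. Otherwise the curvature estimates of \cite{Schoen} would produce a limit as in \ref{main-ii} or \ref{main-iii} for the given metric. By \cite{White17} we can approximate the given metric by bumpy metrics with this property.

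We first fix one of these bumpy metrics and take $h$ from Theorem~\ref{thm:WZ} with $\Lambda'=\Lambda+1$. Let $\C_\varepsilon$ be the compact set of $\varepsilon h$-critical pairs with $\A^{\varepsilon h}=W^{\varepsilon h}$. By Lemma~\ref{lem:width} and Theorem~\ref{thm:WZ}, any sequence of pairs in $\C_{\varepsilon_j}$ with $\varepsilon_j\searrow0$ subconverges to a nonempty, two-sided minimal surface of area at most $\Lambda$ with multiplicity one. Their mean curvature is bounded by $\varepsilon_j\max|h|$, so the convergence is smooth by Allard's theorem and elliptic regularity. The limit is nondegenerate because the metric is bumpy.

For small $\varepsilon$ it follows that $\C_\varepsilon$ consists of smooth, nondegenerate critical points of $\A^{\varepsilon h}$. Stationary pairs satisfy $m=0$, so each element of $\C_\varepsilon$ is isolated by Lemma~\ref{lem:local}~\ref{loc-ii}. Hence $\C_\varepsilon$ is finite.

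If Lemma~\ref{lem:avoid} applied to every element of $\C_\varepsilon$, finitely many applications would give a minimising sequence whose limit set misses $\C_\varepsilon$. This contradicts Lemma~\ref{lem:pitts}. Therefore some element of $\C_\varepsilon$ has index at most $n$ and a component isotopic to $S$. Letting $\varepsilon\searrow0$, we obtain a minimal surface isotopic to $S$ with Morse index at most $n$ and area at most $\Lambda$.

Finally we let the bumpy metrics converge to the given one. By Sharp's compactness theorem for varying metrics \cite{Sharp}, the minimal surfaces subconverge to a connected minimal surface $\Gamma$ with some multiplicity $\ell$, smoothly and graphically away from finitely many points. If $\ell\geq2$ and $\Gamma$ is two-sided, then $\Gamma$ is stable. The approximating surfaces contain two disjoint copies of $\Gamma$ minus some discs, so \ref{main-ii} holds. If $\ell\geq2$ and $\Gamma$ is one-sided, then its double cover is stable. The approximating surfaces contain a copy of this cover minus some discs, so \ref{main-iii} holds. Hence $\ell=1$. The convergence is then smooth everywhere, which proves \ref{main-i}.
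\end{proof}

It remains to show that the surfaces $S_k$ from section~\ref{sec:sweepout} are topologically minimal. The genus two surface $S_1$ is the one which flips the Heegaard torus in \cite{Ketover}. The next lemma is a homological form of Bachman's \cite{Bachman02} observation that such common stabilisations are critical.

\begin{lemma}\label{lem:cocycle}
Let $M=L(p,q)$ with $q\not\equiv\pm1\pmod p$. There is a cocycle $\theta\in C^1(\D_1;\Z_2)$ such that $\theta(b^++b^-)=1$ whenever $b^\pm$ are chains in $\D_1^\pm$ with $\partial b^\pm=c_1$.
\end{lemma}

\begin{proof}
Let $H$ be the inside of $S_1$. We call a vertex \emph{inner} if it bounds a disc in $H$ and \emph{outer} otherwise. An edge is \emph{mixed} if it joins an inner vertex $\alpha$ to an outer vertex $\beta$.

If a nonseparating curve in a one-holed torus compresses to one side, then so does the boundary of that torus, by a band sum of two copies of the disc. As $S_1$ has genus two, the outer vertex $\beta$ of a mixed edge is therefore nonseparating. Let $\rho:=\alpha$ if $\alpha$ is separating. Otherwise let $\rho$ be a curve separating $\alpha$ from $\beta$. In both cases $\rho$ compresses to both sides. The two discs form a sphere, which bounds a ball on exactly one side.

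The sphere cuts $H$ into two solid tori. Let $x_0,x_1\in H_1(H;\Z)$ be their cores, with $x_0$ in the ball. Let $y_0,y_1$ be the analogous cores for the outside of $S_1$. We denote images in $H_1(M;\Z)=\Z_p$ by a bar. Then $\bar x_0=\bar y_0=0$, while $x_1$ and $y_1$ are the two cores of a genus one Heegaard splitting of $M$. Thus $\bar x_1$ and $\bar y_1$ are generators with linking number $\pm1/p$. In particular each determines the other up to sign. We call $\pm\bar x_1$ the \emph{label} of the edge.

The label depends only on $\alpha$. Indeed, if $\alpha$ is separating, then $\bar x_1$ is the nonzero one among the images of the two cores. If $\alpha$ is nonseparating, it is the meridian of one of the two solid tori. Cutting $H$ along its disc leaves a solid torus whose core $x$ is $\pm x_1$ or $\pm x_0$. If $\bar x\neq0$, the label is $\pm\bar x$. If $\bar x=0$, it is the image of a generator of $H_1(H;\Z)/\Z x$. In the same way $\pm\bar y_1$, and hence the label, depends only on $\beta$. So mixed edges with a common vertex have the same label.

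Let $z_\pm\in H_1(M;\Z)$ be the class of the core of $V_\pm$. We set $\theta=1$ on mixed edges with label $\pm z_+$ and $\theta=0$ on all other edges. A triangle has either no mixed edge or two with a common vertex. Hence $\theta$ is a cocycle.

If a mixed edge lies in $\D_1^\pm$, the sphere can be chosen in $V_\pm$ and bounds a ball there. The map $H_1(H;\Z)\to H_1(V_\pm;\Z)\simeq\Z$ is onto and kills $x_0$, so it sends $x_1$ to a generator. The label is therefore $z_\pm$ up to sign. The assumption $q\not\equiv\pm1$ means that $z_-\neq\pm z_+$. Since $c_1$ consists of an inner and an outer vertex, each of $b^\pm$ contains an odd number of mixed edges. Thus $\theta(b^+)=1$ and $\theta(b^-)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lens}]
By Corollary~\ref{cor:ricci} it suffices to find a Heegaard surface of genus $g$ with topological index at most $\max\{1,2g-2\}$. The disc complex of the Heegaard torus consists of two points, which settles $g=1$.

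Let $g\geq2$ and $k:=g-1$. The surface $S_k$ carries $\pi_1(V_\pm)$, so it lies in no ball in $V_\pm$. Hence $\D_k^\pm$ is contractible by Lemma~\ref{lem:solid}. So there are chains $b^\pm$ in $\D_k^\pm$ with $\partial b^\pm=c_k$, and $b^++b^-$ is a $(2k-1)$-cycle in $\D_k$. By Lemma~\ref{lem:cycle} the chains $R^{k-1}b^\pm$ lie in $\D_1^\pm$ and have boundary $c_1$. Lemma~\ref{lem:cocycle} gives
\[
\theta\bigl(R^{k-1}(b^++b^-)\bigr)=1.
\]
Since $\theta\circ R^{k-1}$ is a cocycle, $H_{2k-1}(\D_k;\Z_2)\neq0$. By the Hurewicz theorem $\D_k$ is not $(2k-1)$-connected. Therefore $S_k$ has topological index at most $2k=2g-2$.
\end{proof}

\begin{thebibliography}{99}\small
\setlength{\itemsep}{0pt}
\bibitem{AFM} E.~Acerbi, N.~Fusco and M.~Morini, \emph{Minimality via second variation for a nonlocal isoperimetric problem}, Comm. Math. Phys. 322 (2013).
\bibitem{Bachman02} D.~Bachman, \emph{Critical Heegaard surfaces}, Trans. Amer. Math. Soc. 354 (2002).
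\bibitem{Bachman} D.~Bachman, \emph{Topological index theory for surfaces in 3-manifolds}, Geom. Topol. 14 (2010).
\bibitem{CD} M.~Carr and S.~Devadoss, \emph{Coxeter complexes and graph-associahedra}, Topology Appl. 153 (2006).
\bibitem{Chu} A.~C.-P.~Chu, \emph{Minimal surfaces with arbitrary genus in 3-spheres of positive Ricci curvature}, arXiv:2508.06019.
\bibitem{CL} A.~C.-P.~Chu and Y.~Li, \emph{Existence of 5 minimal tori in 3-spheres of positive Ricci curvature}, preprint (2024).
\bibitem{CLW} A.~C.-P.~Chu, Y.~Li and Z.~Wang, \emph{An enumerative min-max theorem for minimal surfaces}, arXiv:2601.01736.
\bibitem{CicaleseLeonardi} M.~Cicalese and G.~P.~Leonardi, \emph{A selection principle for the sharp quantitative isoperimetric inequality}, Arch. Ration. Mech. Anal. 206 (2012).
\bibitem{CGK} T.~H.~Colding, D.~Gabai and D.~Ketover, \emph{On the classification of Heegaard splittings}, Duke Math. J. 167 (2018).
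\bibitem{Harer} J.~L.~Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986).
\bibitem{Ketover} D.~Ketover, \emph{Flipping Heegaard splittings and minimal surfaces}, preprint (2022).
\bibitem{KLS} D.~Ketover, Y.~Liokumovich and A.~Song, \emph{On the existence of minimal Heegaard surfaces}, preprint (2019).
\bibitem{KMN} D.~Ketover, F.~C.~Marques and A.~Neves, \emph{The catenoid estimate and its geometric applications}, J. Differential Geom. 115 (2020).
\bibitem{Lawson} H.~B.~Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970).
\bibitem{MN16} F.~C.~Marques and A.~Neves, \emph{Morse index and multiplicity of min-max minimal hypersurfaces}, Camb. J. Math. 4 (2016).
\bibitem{MN21} F.~C.~Marques and A.~Neves, \emph{Morse index of multiplicity one min-max minimal hypersurfaces and topology}, Adv. Math. 378 (2021).
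\bibitem{MSY} W.~H.~Meeks, L.~Simon and S.-T.~Yau, \emph{Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature}, Ann. of Math. 116 (1982).
\bibitem{MY} W.~H.~Meeks and S.-T.~Yau, \emph{The classical Plateau problem and the topology of three-dimensional manifolds}, Topology 21 (1982).
\bibitem{Mess} G.~Mess, \emph{Unit tangent bundle subgroups of the mapping class groups}, IH\'ES preprint (1990).
\bibitem{Pitts} J.~T.~Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.
\bibitem{PR} J.~T.~Pitts and J.~H.~Rubinstein, \emph{Existence of minimal surfaces of bounded topological type in three-manifolds}, Proc. Centre Math. Anal. Austral. Nat. Univ. 10 (1986).
\bibitem{SS} L.~Sarnataro and D.~Stryker, \emph{Optimal regularity for minimizers of the prescribed mean curvature functional over isotopies}, preprint (2023).
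\bibitem{SSWZ} L.~Sarnataro, D.~Stryker, Z.~Wang and X.~Zhou, \emph{Existence of free boundary minimal disks in convex regions}, arXiv:2606.02396.
\bibitem{Scharlemann} M.~Scharlemann, \emph{Proximity in the curve complex: boundary reduction and bicompressible surfaces}, Pacific J. Math. 228 (2006).
\bibitem{Schoen} R.~Schoen, \emph{Estimates for stable minimal surfaces in three-dimensional manifolds}, Ann. of Math. Stud. 103 (1983).
\bibitem{Schulz} M.~B.~Schulz, \emph{Equivariant free boundary minimal discs and annuli in ellipsoids}, arXiv:2406.13465.
\bibitem{Sharp} B.~Sharp, \emph{Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. 106 (2017).
\bibitem{Smith} F.~R.~Smith, \emph{On the existence of embedded minimal 2-spheres in the 3-sphere, endowed with an arbitrary Riemannian metric}, PhD thesis, University of Melbourne, 1982.
\bibitem{WZ} Z.~Wang and X.~Zhou, \emph{Existence of four minimal spheres in $S^3$ with a bumpy metric}, arXiv:2305.08755.
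\bibitem{White94} B.~White, \emph{A strong minimax property of nondegenerate minimal submanifolds}, J. Reine Angew. Math. 457 (1994).
\bibitem{White17} B.~White, \emph{On the bumpy metrics theorem for minimal submanifolds}, Amer. J. Math. 139 (2017).
\end{thebibliography}

\end{document}
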